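\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbk}{\Bbbk}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Tlog}{T^{\log}}
\newcommand{\tB}{\widetilde B}
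\newcommand{\dbb}[1]{[\![#1]\!]}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Decomposition of F-bundles without separation of eigenvalues]{Decomposition of F-bundles without separation of eigenvalues and splitting of the quantum connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral decomposition theorem of Hinault, Yu, Zhang and Zhang writes a maximal F-bundle locally as a product, provided that the Euler vector field has disjoint spectra on the prospective factors.
In this paper, we remove both the disjointness and the maximality.
Every idempotent in the algebra generated by the residues of an F-bundle lifts to a unique horizontal projector, and we give a necessary and sufficient condition for a splitting to be a product.
It follows that F-bundles have unique factorization.
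The results hold over every complete non-archimedean field of characteristic zero, and we find the optimal radius of convergence.
We also treat logarithmic and complex analytic F-bundles.
The proof relies on a closed formula for the projector which has integer coefficients.
As an application, we prove Seidel's splitting conjecture for the quantum connection of a monotone symplectic manifold, over every ring in which the order of the torsion of the cohomology is invertible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}

The genus zero Gromov-Witten invariants of a variety assemble into a flat meromorphic connection.
The notion of F-bundle abstracts this connection in a way that makes sense in formal and in non-archimedean geometry.
Hinault, Yu, Zhang and Zhang proved that a maximal F-bundle is locally a product of maximal F-bundles indexed by the eigenvalues of the Euler vector field action \cite[Theorems 1.1 and 1.2]{HYZZ}.
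The factors are the origin of the birational invariants called atoms \cite{KKPY}.

That theorem has four hypotheses: the factors are separated by the eigenvalues of one particular operator, the F-bundle is maximal, there are no logarithmic poles on the base, and the absolute value is trivial on $\bbQ$.
Each of them excludes natural examples.
Distinct factors of a quantum cohomology ring often share an eigenvalue (Example~\ref{ex:square}).
Maximality is lost on restricting to the even classes or to the Hodge classes.
The limiting points at which one studies blowups and projective bundles are logarithmic.
Finally, $p$-adic coefficients occur in the work of Seidel \cite{Seidel}, who conjectured that every decomposition of quantum cohomology by idempotents, over any integral domain, induces a canonical splitting of the quantum connection.

The purpose of this paper is to determine what is true without these hypotheses.

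\subsection{Main results}

Let $\bbk$ be a field of characteristic $0$, and let $(\cH,\nabla)$ be an F-bundle over a germ $(B,b)$; the definitions are recalled in Section~\ref{sec:def}.
Its residues along $u=0$ are the commuting endomorphisms
\[ \mu(\xi)=u\nabla_\xi|_{u=0}\quad(\xi\in TB),\qquad K=u^2\nabla_{\partial_u}|_{u=0}. \]
Their values at $b$ generate a unital algebra $\cA_b\subset\End(\cH_{b,0})$.
We call a decomposition of $\cH_{b,0}$ \emph{spectral} if its projectors lie in $\cA_b$.
The decompositions allowed in \cite{HYZZ} are those whose projectors are polynomials in $K_b$ alone.
A \emph{splitting} is a direct sum decomposition $\cH=\bigoplus\cH_i$ preserved by $\nabla$.
It is a \emph{product decomposition} if moreover $B\simeq\prod B_i$ and $\cH_i$ is pulled back from $B_i$.

\subsubsection{Decomposition theorems}

\begin{theorem}[Decomposition]\label{thm:main}
Let $(\cH,\nabla)$ be an F-bundle over a formal germ, or over a non-archimedean analytic germ of arbitrary residue characteristic.
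\begin{enumerate}
\item Every spectral decomposition $\cH_{b,0}=\bigoplus H_i$ extends uniquely to a splitting $\cH=\bigoplus\cH_i$.
\item Let $e_i$ be the projector of $\cH|_{u=0}$ onto $\cH_i|_{u=0}$. The splitting is a product decomposition if and only if $e_i\,\mu(TB)\subset\mu(TB)$ for all $i$.
\item If $\cH$ is maximal, then a decomposition of $\cH_{b,0}$ extends to a product decomposition if and only if it is stable under $\mu_b(T_bB)$. The extension is then unique, and its factors are maximal.
\end{enumerate}
\end{theorem}

Thus the Euler vector field plays no role in the maximal case, and a maximal F-bundle is indecomposable exactly when the algebra $\cA_b\simeq T_bB$ is local.
For arbitrary F-bundles we obtain the following structure theorem.

\begin{theorem}[Unique factorization, Theorem~\ref{thm:UF}]
Every F-bundle over a formal, non-archimedean or complex analytic germ is a product of indecomposable F-bundles. The factors are unique up to order and isomorphism.
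\end{theorem}

The proof in \cite{HYZZ} decomposes the base first, and then splits the bundle by a recursion in the $u$-direction.
That recursion inverts the commutator with $K_b$, which is impossible when two factors share an eigenvalue.
We proceed in the opposite order.
We lift an idempotent $e$ to a \emph{differential operator} $a$ built from the connection; in the maximal case $a=u\nabla_\xi$, where $\mu(\xi)=e$.
The horizontal projector is then
\begin{equation}\label{eq:E}
E=a+(2a-1)\sum_{k\ge1}\binom{2k-1}{k}(a-a^2)^k.
\end{equation}
It appears to be a differential operator of infinite order, but it commutes with functions and with the connection (Lemma~\ref{lem:lift}).
We then recover $B_i$ as a quotient of $B$ by vector fields along which $\cH_i$ has no pole.

\subsubsection{Convergence}

Over a non-archimedean field, \eqref{eq:E} converges without shrinking the base, so the splitting is global (Remark~\ref{rem:global}).
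For the product decomposition we find the exact radius.
Put $\rho=|p|^{1/(p-1)}$ if the residue characteristic is $p>0$, and $\rho=1$ if it is $0$.

\begin{theorem}[Optimal radius, Theorem~\ref{thm:radius}]
Consider an F-bundle over the open unit polydisk which is defined and maximal over the valuation ring, and a $\mu_b$-stable decomposition of its central fiber defined over the valuation ring.
Then the product decomposition holds on $\{|t|<\rho\}\times\{|u|<1\}$, and $\rho$ cannot be increased.
\end{theorem}

Over $\bbC$, the Stokes phenomenon obstructs the decomposition by eigenvalues.
It does not obstruct the new decompositions.

\begin{theorem}[Complex analytic case, Theorem~\ref{thm:complex}]
Theorem~\ref{thm:main} holds for complex analytic F-bundles such that $K_b$ has a single eigenvalue.
If $K_b$ has several eigenvalues, then every nontrivial spectral splitting can be made divergent without changing the formal type of the F-bundle.
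\end{theorem}

\subsubsection{Logarithmic F-bundles}

Part (1) of Theorem~\ref{thm:main} remains true in the presence of logarithmic poles along $D=\{q_1\cdots q_s=0\}$. Part (3) does not, and is replaced by the following.

\begin{theorem}[Theorem~\ref{thm:log}]
A splitting of a maximal logarithmic F-bundle is a product decomposition if and only if no component of $D$ is a pole of two summands.
After the substitution $q_j\mapsto q_j\exp(\tau_j)$, it is always a fiber product over the germ with coordinates $q_1,\dots,q_s$.
\end{theorem}

\subsubsection{Application to the splitting of the quantum connection}

Since \eqref{eq:E} has no denominators, it applies to big quantum cohomology over a ring of divided power series.

\begin{theorem}[Theorem~\ref{thm:seidel}]
Let $M$ be a closed monotone symplectic manifold, $R$ any commutative ring, and $H=(H^*(M;\bbZ)/\mathrm{torsion})\otimes R[q^{\pm1}]$.
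Every decomposition of the small quantum cohomology ring $H$ by idempotents of degree $0$ extends canonically to a graded splitting of $H\dbb{u}$ preserved by $uq\partial_q+c_1(M)\ast$.
\end{theorem}

This proves \cite[Conjecture 1.1]{Seidel} whenever the order of the torsion subgroup of $H^*(M;\bbZ)$ is invertible in $R$.
In particular it holds for all $M$ over fields of characteristic $0$, and for all $R$ when the cohomology is torsion-free.
We do not treat torsion classes, because the Gromov-Witten axioms that we quote are stated modulo torsion.

\subsection{Related works}

The theorem of \cite{HYZZ} is used, with the hypotheses of maximality and disjoint spectra, in \cite[Theorem 4.1]{KKPY}, \cite[Theorem 2.1]{CCKKM} and \cite[Theorem 4.11]{CKK}.
For the base alone, the decomposition of an F-manifold along the local factors of its tangent algebra is due to Hertling \cite[Theorem 2.11]{Hertling}; formal and non-archimedean versions are in \cite[\S3.2]{HYZZ}.
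For semisimple Frobenius manifolds, the formal splitting at coalescing eigenvalues goes back to Dubrovin \cite[Lecture 3]{Dubrovin}.
In the semisimple case, the vanishing of the corresponding Stokes multipliers was proved by Cotti, Dubrovin and Guzzetti \cite{CDG}, see also \cite{Sabbah}.
Theorem~\ref{thm:complex} needs no semisimplicity, not even generically.
The fiber product in Theorem~\ref{thm:log} is modeled on the decompositions of Iritani-Koto \cite{IK} and Iritani \cite{Iritani}.

Seidel \cite{Seidel} records his conjecture as known for splittings by eigenvalues with invertible differences, for semisimple rings over a field of characteristic $0$, and in characteristic $p$.
He proves it over rings of $p$-adic integers in the absence of $p$-torsion, with a decay estimate for the coefficients.
We do not recover that estimate, and we do not compare the two splittings.

Formula \eqref{eq:E} is the classical formula for lifting idempotents, familiar in deformation quantization \cite{Fedosov}.
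The principle that a module over a quantized algebra splits when its support is disconnected underlies Sibuya's block diagonalization \cite{Sibuya} and the theory of deformation quantization modules \cite{KS}; Lemma~\ref{lem:lift} is an elementary form of it over $\bbZ$.
The passage from a Gevrey estimate to convergence in Theorem~\ref{thm:complex} is inspired by Ramis \cite{Ramis}.

\section{Basic definitions and examples}\label{sec:def}

In this section, we fix the notation, establish two properties of the residue algebra, and illustrate the hypotheses of Theorem~\ref{thm:main}.

\subsection{Notion of F-bundle}

A \emph{germ} $(B,b)$ is given by its local ring $(\cO,\fm)$, which is of one of three kinds: formal power series over $\bbk$; convergent power series over a complete, nontrivially valued non-archimedean field $\bbk$; or convergent power series over $\bbk=\bbC$.
In each case $\cO$ is noetherian, henselian and factorial, and the inverse function theorem holds.
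We write the coordinates as $(q_1,\dots,q_s,t_1,\dots,t_n)$ and put $D=\{q_1\cdots q_s=0\}$.
Let $TB$ be the module of vector fields, and $\Tlog$ the submodule spanned by the $q_j\partial_{q_j}$ and the $\partial_{t_l}$.
Let $\cO_u$ be the ring of the same kind with one more variable $u$.

\begin{definition}[{\cite[\S2.1]{HYZZ}}]
A \emph{logarithmic F-bundle} over $(B,D)$ is a finite free $\cO_u$-module $\cH$ with a flat meromorphic connection $\nabla$, such that $u^2\nabla_{\partial_u}$ and the $u\nabla_\xi$ with $\xi\in\Tlog$ preserve $\cH$.
It is an \emph{F-bundle} if $D=\emptyset$.
It is \emph{maximal} if there is $h\in\cH_{b,0}$ such that $w\mapsto\mu_b(w)h$ is an isomorphism $\Tlog/\fm\Tlog\to\cH_{b,0}$.
\end{definition}

For $f\in\cO_u$ and $\xi,\eta\in\Tlog$, flatness gives
\begin{equation}\label{eq:comm}
\begin{aligned}
[u\nabla_\xi,f]&=u\,\xi(f), & [u\nabla_\xi,u\nabla_\eta]&=u\cdot u\nabla_{[\xi,\eta]},\\
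[u^2\nabla_{\partial_u},f]&=u^2\partial_uf, & [u^2\nabla_{\partial_u},u\nabla_\xi]&=u\cdot u\nabla_\xi.
\end{aligned}
\end{equation}
So $K$ and the $\mu(\xi)$ are commuting $\cO$-linear endomorphisms of $\cH|_{u=0}$.
The \emph{residue algebra} $\cA$ is the unital $\cO$-algebra they generate, and $\cA_b$ is its image in $\End(\cH_{b,0})$.

\begin{definition}
A \emph{splitting} is a decomposition $\cH=\bigoplus_i\cH_i$ whose projectors $E_i$ are horizontal. We write $e_i=E_i|_{u=0}$.
It is a \emph{product decomposition} if there are logarithmic F-bundles $\cG_i$ over $(B_i,D_i)$ and an isomorphism $(\pi_i)\colon B\to\prod B_i$ such that $D=\bigcup\pi_i^{-1}(D_i)$ and $\cH_i\simeq\pi_i^*\cG_i$ as bundles with connection.
\end{definition}

\subsection{The residue algebra}

\begin{lemma}\label{lem:hensel}
The map $\cA\to\cA_b$ is bijective on idempotents.
\end{lemma}

\begin{proof}
The algebra $\cA$ is commutative and finite over the henselian ring $\cO$, so the claim holds for $\cA\to\cA/\fm\cA$.
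If $x\in\cA$ maps to $0$ in $\cA_b$, then its matrix has entries in $\fm$, and a power of $x$ lies in $\fm\cA$ by the Cayley-Hamilton theorem.
So the surjection $\cA/\fm\cA\to\cA_b$ has nilpotent kernel.
\end{proof}

\begin{lemma}\label{lem:cyclic}
If $\cH$ is maximal, then every endomorphism of $\cH|_{u=0}$ commuting with $\mu(\Tlog)$ equals $\mu(\xi)$ for a unique $\xi\in\Tlog$.
In particular $\mu\colon\Tlog\to\cA$ is an isomorphism.
The same holds in the fiber at $b$.
\end{lemma}

\begin{proof}
Lift $h$ to $\cH|_{u=0}$. Then $\xi\mapsto\mu(\xi)h$ is an isomorphism $\Tlog\to\cH|_{u=0}$.
If $\phi$ commutes with $\mu(\Tlog)$, take the unique $\xi$ with $\phi h=\mu(\xi)h$.
Then $\phi-\mu(\xi)$ kills $\mu(\eta)h$ for every $\eta$, so it vanishes.
The argument applies equally in the fiber.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:square}
Let $X$ be a Fano variety without odd cohomology, and suppose that its small quantum cohomology at a complex point $q$ has local factors $A_1,\dots,A_r$ with $r\ge2$.
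The quantum cohomology of $X\times X$ at $(q,q)$ has local factors $A_i\otimes A_j$.
The first Chern class has the same eigenvalue on $A_i\otimes A_j$ as on $A_j\otimes A_i$, so it never separates the factors.
\end{example}

\begin{example}
Over a line, let $\nabla=d+\diag(d(t/u),d(t^2/u))$.
The evident splitting is spectral, and $\mu_b(T_bB)$ is stable under its projectors.
But $\mu(TB)=\cO\cdot\diag(1,2t)$ is not, so the condition in Theorem~\ref{thm:main}(2) cannot be tested on $\mu_b$ alone.
Over a point, let $\nabla=d+N\,du/u$ with $N$ a nilpotent Jordan block of size $2$.
Every decomposition of the fiber is stable under $\cA_b=\bbk$, but no nontrivial one extends.
So without maximality, stability cannot replace the condition that the projectors lie in $\cA_b$.
\end{example}

\section{Splitting of F-bundles}\label{sec:split}

In this section, we construct the horizontal projectors, first as formal series in $u$ and then analytically.
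Logarithmic poles are allowed, and maximality is not assumed.

\subsection{The formal case}

\begin{lemma}\label{lem:lift}
Let $V$ be a $u$-adically complete and separated $\bbZ[u]$-module.
Let $\cD$ be a ring of additive endomorphisms of $V$, generated by $u$ and a set $\Sigma$ such that
\[ [x,y]\in u\cD\quad\text{and}\quad[x,u]\in u^2\cD\qquad\text{for all }x,y\in\Sigma. \]
Suppose that $a\in\cD$ induces an idempotent endomorphism $e$ of $V/uV$.
\begin{enumerate}
\item The series \eqref{eq:E} converges $u$-adically. Its sum $E$ is the unique idempotent endomorphism of $V$ which commutes with $\cD$ and induces $e$.
\item $E$ commutes with every endomorphism which commutes with $\cD$.
\item If $e_1,\dots,e_r$ are orthogonal idempotents of this kind with sum $1$, then so are $E_1,\dots,E_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis gives $\cD u\subset u\cD$.
So each $u^k\cD$ is a two-sided ideal, and $\cD$ preserves each $u^kV$.
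The ring $\cD/u\cD$ is commutative, and $u$ is central in $\cD/u^2\cD$.
By the Leibniz rule $[\cD,u^k\cD]\subset u^{k+1}\cD$, and therefore
\begin{equation}\label{eq:adnil}
(\ad a)^k(\cD)\subset u^k\cD\qquad(k\ge0).
\end{equation}
Put $z=a-a^2$. We have $zV\subset uV$ and $[z,u^k]\in u^{k+1}\cD$, so $z$ maps $u^kV$ into $u^{k+1}V$.
Hence the series converges.

Fix $N\ge1$. Through $a$, the group $V/u^NV$ is a module over the torsion-free ring
\[ \bbZ[y]/(y-y^2)^N=\bbZ[y]/(y^N)\times\bbZ[y]/((y-1)^N). \]
The series \eqref{eq:E} defines an element $\epsilon$ of this ring with
\[ 2\epsilon-1=(2y-1)\sum_{k\ge0}\binom{2k}{k}(y-y^2)^k=(2y-1)\bigl(1-4(y-y^2)\bigr)^{-1/2}. \]
The square of the right hand side is $1$, so $\epsilon$ is idempotent.
It is congruent to $y$ modulo nilpotents, so $\epsilon=(0,1)$.
Thus $V/u^NV=V_0\oplus V_1$, where
\[ V_\lambda=\ker(a-\lambda)^N=\ker(a-\lambda)^{2N}, \]
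and $E$ induces the projector onto $V_1$.
For $x\in\cD$ we have
\[ (a-\lambda)^{2N}x=\sum_{k=0}^{2N}\binom{2N}{k}(\ad a)^k(x)\,(a-\lambda)^{2N-k}. \]
The terms with $k\le N$ vanish on $V_\lambda$ by definition, and those with $k\ge N$ vanish by \eqref{eq:adnil}.
So $x$ preserves $V_0$ and $V_1$.
Since $N$ is arbitrary, $E$ is an idempotent commuting with $\cD$. It induces $e$ modulo $u$.

Part (2) is clear from the formula.
Now observe that an idempotent $F$ which commutes with $u$ and vanishes modulo $u$ is zero, because $FV=F^kV\subset u^kV$ for all $k$.
If $E'$ is another idempotent as in (1), it commutes with $E$ by (2). The observation applies to $E(1-E')$ and $E'(1-E)$, so $E=E'$.
For (3), apply it first to $E_iE_j$ with $i\ne j$, and then to $1-\sum E_i$.
\end{proof}

\begin{proposition}\label{prop:formal}
Let $\cH$ be a logarithmic F-bundle over a germ of any kind.
Every spectral decomposition of $\cH_{b,0}$ extends uniquely to a splitting of $\widehat\cH=\cH\otimes_{\cO_u}\cO\dbb{u}$.
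\end{proposition}

\begin{proof}
Take $V=\widehat\cH$, and let $\Sigma$ consist of $\cO\dbb{u}$, $u^2\nabla_{\partial_u}$ and the $u\nabla_\xi$ with $\xi\in\Tlog$.
The hypothesis of Lemma~\ref{lem:lift} holds by \eqref{eq:comm}, and the image of $\cD$ in $\End(V/uV)$ is $\cA$.
An endomorphism commutes with $\cD$ exactly when it is $\cO\dbb{u}$-linear and horizontal.
Lift the given projectors to $e_i\in\cA$ by Lemma~\ref{lem:hensel}, and then to $E_i$ by Lemma~\ref{lem:lift}.

Let $E_i'$ be a horizontal idempotent with the same value as $E_i$ at $(b,0)$.
It commutes with $E_i$. So $E_i(1-E_i')$ and $E_i'(1-E_i)$ are idempotent matrices over a local ring which vanish at the closed point. Hence they are zero, and $E_i'=E_i$.
\end{proof}

\subsection{The non-archimedean case}

Fix a basis of $\cH$, let $(\xi_j)$ be the standard basis of $\Tlog$, and write
\[ u\nabla_{\xi_j}=u\xi_j+A_j,\qquad u^2\nabla_{\partial_u}=u^2\partial_u+U. \]
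Express an idempotent $e\in\cA$ as a polynomial $P$ over $\cO$ in the matrices $A_j|_{u=0}$ and $U|_{u=0}$.
Let $a$ be the same polynomial in the operators $u\nabla_{\xi_j}$ and $u^2\nabla_{\partial_u}$, with the factors in a fixed order.

\begin{lemma}\label{lem:banach}
For small $\delta>0$, let $R_\delta\subset\cO\dbb{u}$ be a Banach algebra on which the Taylor coefficients are continuous. Suppose that, as $\delta\to0$,
\begin{enumerate}
\item the coefficients of $P$ and the entries of $A_j|_{u=0}$ and $U|_{u=0}$ have norm $O(1)$;
\item the entries of $A_j-A_j|_{u=0}$ and $U-U|_{u=0}$, and the operators $u\xi_j$ and $u^2\partial_u$, have norm $O(\delta)$.
\end{enumerate}
Then $E$ has entries in $R_\delta$ for all sufficiently small $\delta$.
\end{lemma}

\begin{proof}
As operators on column vectors over $R_\delta$, we have $\|e\|=O(1)$ and $\|a-e\|=O(\delta)$.
Since $e=e^2$, it follows that $\|a-a^2\|=O(\delta)$.
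The $k$-th binomial coefficient in \eqref{eq:E} has absolute value at most $4^k$, so the series converges in operator norm for small $\delta$.
By continuity of the Taylor coefficients, its sum agrees with the $u$-adic one.
\end{proof}

\begin{proposition}\label{prop:NA}
Over a non-archimedean germ, the splitting of Proposition~\ref{prop:formal} converges.
\end{proposition}

\begin{proof}
Let $C$ be the affinoid algebra of a closed polydisk on which $P$, and $A_j$ and $U$ for small $|u|$, are defined.
Take $R_\delta=C\langle\delta^{-1}u\rangle$ with the norm $\|\sum f_ku^k\|=\max\|f_k\|\delta^k$.
The $\xi_j$ are bounded on $C$, the operator $u\partial_u$ has norm at most $1$, and $\|u\|=\delta$.
So Lemma~\ref{lem:banach} applies.
\end{proof}

\begin{remark}\label{rem:global}
This argument works over any smooth affinoid algebra $C$ over which $\cH$ is free and $P$ is defined, and it does not shrink the base.
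The local projectors glue by the uniqueness in Lemma~\ref{lem:lift}.
Hence over a smooth non-archimedean analytic space, every global idempotent section of the sheaf of residue algebras lifts to a global horizontal projector.
\end{remark}

\subsection{The complex analytic case}

For a function $f$ holomorphic on the unit polydisk with coordinates $z=(q,t)$, put $d(z)=1-\max|z_j|$ and $\|f\|_k=\sup d(z)^k|f(z)|$.
Cauchy's estimate on a disk of radius $d(z)/(k+1)$ gives Nagumo's inequality
\begin{equation}\label{eq:nagumo}
\|\partial_{z_j}f\|_{k+1}\le3(k+1)\|f\|_k.
\end{equation}

\begin{theorem}\label{thm:complex}
Let $\cH$ be a logarithmic F-bundle over a complex analytic germ.
\begin{enumerate}
\item If $K_b$ has a single eigenvalue, then every spectral decomposition extends to a holomorphic splitting.
\item Suppose that $D=\emptyset$, that $K_b$ has at least two eigenvalues, and that $\cH=\cH_1\oplus\cH_2$ is a splitting into nonzero summands extending a spectral decomposition.
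Then there is a holomorphic F-bundle structure $\nabla'$ on $\cH$, conjugate to $\nabla$ under $1+u\End\widehat\cH$, for which this decomposition does not extend holomorphically.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write $E=\sum E^{(k)}u^k$ for one of the formal projectors. We first prove a Gevrey estimate, which does not use the assumption on $K_b$.
Rescale $z$ so that $P$, $A_j$ and $U$ are bounded on the unit polydisk for small $|u|$.
Let $R_\delta$ consist of the series with
\[ \Bigl\|\sum f_ku^k\Bigr\|=\sum_k\|f_k\|_k\,\frac{\delta^k}{k!}<\infty. \]
This is a Banach algebra, since $(k+l)!\ge k!\,l!$.
We have $\|u\xi_j\|\le3\delta$ by \eqref{eq:nagumo}, and $\|u^2\partial_u\|\le\delta$ because $\|f\|_{k+1}\le\|f\|_k$.
The remaining hypotheses of Lemma~\ref{lem:banach} follow from Cauchy's estimates in $u$.
So there are $C,\gamma>0$ such that
\begin{equation}\label{eq:gevrey}
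|E^{(k)}(z)|\le C\,k!\,\gamma^{-k}\qquad\text{whenever }d(z)\ge1/2.
\end{equation}

Write $U=\sum U_ku^k$. The coefficient of $u^{k+1}$ in the equation $u^2\partial_uE+[U,E]=0$ is
\begin{equation}\label{eq:rec}
kE^{(k)}+[U_0,E^{(k+1)}]+\sum_{l=0}^k[U_{k+1-l},E^{(l)}]=0.
\end{equation}
By assumption $\ad K_b$ is nilpotent.
So we may choose the norm on the space of matrices so that $\|\ad K_b\|<\gamma/2$; this changes only the constant $C$ in \eqref{eq:gevrey}.
Choose a neighborhood $W\subset\{d\ge1/2\}$ of $b$ on which $\|\ad U_0\|\le\gamma/2$.
Choose $r>0$ such that $L=\sum_{k\ge1}r^{k-1}\sup_W\|\ad U_k\|$ is finite, and put $y_k=r^k\sup_W|E^{(k)}|$.
Then \eqref{eq:rec} gives
\[ ky_k\le\frac{\gamma}{2r}\,y_{k+1}+L\max_{l\le k}y_l. \]
Suppose that $(y_k)$ is unbounded.
Then $y_{k_0}=\max_{l\le k_0}y_l>0$ for some $k_0\ge L+\gamma/(2r)$, and by induction
\[ y_{k+1}\ge\frac{2r}{\gamma}(k-L)\,y_k\ge y_k\qquad(k\ge k_0). \]
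So the ratio of consecutive terms of the sequence $\gamma^k\sup_W|E^{(k)}|/k!$ is at least $2(k-L)/(k+1)$, which tends to $2$.
This contradicts \eqref{eq:gevrey}.
Hence $(y_k)$ is bounded, and $E$ converges on $W\times\{|u|<r\}$.

(2) The operator $K_b$ of the F-bundle $\cN=\Hom(\cH_2,\cH_1)$ has an eigenvalue $\lambda\ne0$.
By the Hukuhara-Turrittin theorem \cite[Theorem 19.1]{Wasow}, on a narrow sector around the ray where $\lambda/u<0$, the connection $\cN|_b$ has a nonzero horizontal section $Y$ with $\log|Y|=\operatorname{Re}(\lambda/u)+o(1/|u|)$.
Extend $Y$ by parallel transport in $t$.
By Gr\"onwall's inequality this multiplies its size by at most $\exp(O(|t|/|u|))$.
So $Y=O(\exp(-c/|u|))$ for some $c>0$, uniformly for small $t$.
Fix a small $u_0$ on the ray, and put
\[ Z(t,u)=\frac{u}{2\pi\sqrt{-1}}\int_0^{u_0}\frac{Y(t,w)}{w(w-u)}\,dw. \]
By the Cauchy-Heine theorem \cite{Balser}, $Z$ continues to a sector of opening greater than $2\pi$, its two branches on the overlap differ by $Y$, and it has an asymptotic expansion $\widehat Z\in u\widehat\cN$ of Gevrey order $1$, uniformly in $t$.

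Since $Y$ is horizontal, $u^2\nabla_{\partial_u}Z$ and the $u\nabla_\xi Z$ are single-valued.
They are bounded, hence holomorphic at $u=0$, with Taylor series $u^2\nabla_{\partial_u}\widehat Z$ and $u\nabla_\xi\widehat Z$.
The product of two sections of $\cN\subset\End\cH$ is zero, so
\[ \nabla'=(1+\widehat Z)^{-1}\circ\nabla\circ(1+\widehat Z)=\nabla+\nabla\widehat Z \]
is a holomorphic F-bundle structure with the same residues as $\nabla$.
Its unique formal splitting has first projector $(1-\widehat Z)E_1(1+\widehat Z)=E_1+\widehat Z$.
By Watson's lemma \cite{Balser}, a function on a sector of opening greater than $\pi$ is determined by its expansion of Gevrey order $1$.
So if $\widehat Z$ converged, $Z$ would be single-valued, contrary to $Y\ne0$.
\end{proof}

Applying (1) to each summand, we see that the finest spectral splitting of a holomorphic F-bundle converges if and only if the splitting by eigenvalues of $K_b$ does.

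\section{Product decompositions of F-bundles}\label{sec:product}

In this section, we determine when a splitting is a product (Theorem~\ref{thm:criterion}) and complete the proof of Theorem~\ref{thm:main}.
We then deduce unique factorization, the optimal radius and the logarithmic decomposition theorem.
Unless stated otherwise, the germ is of any of the three kinds.

\subsection{Descent along vector fields}

The first lemma is a form of the Frobenius theorem, with explicit formulas that we will need later.

\begin{lemma}\label{lem:descent}
Let $\cH$ be a logarithmic F-bundle.
Partition the coordinates as $(x,y)$, where $x=(x_1,\dots,x_r)$ is a subset of the $t$-coordinates.
Let $X_k=\partial_{x_k}+\sum_lg_{kl}\partial_{y_l}$, $1\le k\le r$, be commuting elements of $\Tlog$ with $\mu(X_k)=0$.
Then there is a retraction $\pi$ of $B$ onto $B'=\{x=0\}$ such that the $X_k$ span $\ker d\pi$, $D=\pi^{-1}(D\cap B')$, and $\cH\simeq\pi^*(\cH|_{B'})$.
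\end{lemma}

\begin{proof}
Since $\mu(X_k)=0$, the commuting operators $\nabla_{X_k}$ preserve $\cH$.
For $f\in\cO$ and $v\in\cH$, put
\begin{equation}\label{eq:Pi}
\Pi f=\sum_{\alpha\in\bbN^r}\frac{(-x)^\alpha}{\alpha!}X^\alpha f,\qquad \Pi v=\sum_{\alpha\in\bbN^r}\frac{(-x)^\alpha}{\alpha!}\nabla_X^\alpha v.
\end{equation}
These series converge formally.
In the non-archimedean case, $X_k$ and $\nabla_{X_k}$ are bounded operators on a small closed polydisk, and $|1/\alpha!|$ grows at most exponentially.
In the complex case, iterating \eqref{eq:nagumo} bounds $X^\alpha f$ and $\nabla_X^\alpha v$ by $C^{|\alpha|+1}|\alpha|!$ near the origin, and $|\alpha|!/\alpha!\le r^{|\alpha|}$.
So in both cases the series converge for small $x$.

As $X_k(x_l)=\delta_{kl}$, the sums $X_k\Pi f$ and $\nabla_{X_k}\Pi v$ telescope to zero.
Also $\Pi f=f$ and $\Pi v=v$ on $x=0$.
Hence $(x,\Pi y)$ is a coordinate system in which $X_k=\partial_{x_k}$.
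The $X_k$ preserve the ideal $(q_j)$, so $\Pi q_j$ is a unit multiple of $q_j$.
Put $\pi=\Pi y$.
Applying $\Pi$ to a basis of $\cH$ gives a basis in which the connection matrices in the $x$-directions vanish.
By flatness, the other connection matrices do not depend on $x$.
\end{proof}

\begin{remark}\label{rem:basis}
Consider a direct summand of the module spanned by the $\partial_{t_l}$ which is closed under brackets.
Over a local ring it is free, and a maximal minor of the matrix of a basis is a unit.
So it has a basis of the form $X_k=\partial_{x_k}+\sum_lg_{kl}\partial_{y_l}$.
The brackets of the $X_k$ lie in the summand and have no $\partial_x$-components, so they vanish.
\end{remark}

We call $\{q_j=0\}$ a \emph{pole} of $\cH$ if $u\nabla_{\partial_{q_j}}$ does not preserve $\cH$. Put
\[ \cF(\cH)=\{\xi\in TB:\nabla_\xi\cH\subset\cH\}. \]
This module is closed under brackets. Let $\cF_b(\cH)\subset T_bB$ be the space of values at $b$ of its elements.

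\begin{lemma}\label{lem:reduce}
Suppose that every component of $D$ is a pole of $\cH$.
Then $\cF(\cH)$ is the kernel of $\mu$ on $\Tlog$.
Moreover, there are a submersion $\pi\colon B\to B'$ and a logarithmic F-bundle $\cG$ over $(B',D')$ such that $D=\pi^{-1}(D')$, $\cH\simeq\pi^*\cG$ and $\ker d_b\pi=\cF_b(\cH)$.
\end{lemma}

\begin{proof}
The matrix of $u\nabla_{\partial_{q_j}}$ has a pole along $q_j=0$, and those in the other coordinate directions do not.
So $q_j$ divides $\xi(q_j)$ for every $\xi\in\cF(\cH)$, which proves the first claim.

For the second claim we use induction on $\dim B$.
If $\cF_b(\cH)=0$, take the identity.
Otherwise choose $X\in\cF(\cH)$ with $X(b)\ne0$.
It is logarithmic, so after dividing by a unit we have $X(x)=1$ for some $t$-coordinate $x$.
Lemma~\ref{lem:descent} with $r=1$ gives new coordinates $(x,y)$ in which $\cH$ is pulled back from $\cH'=\cH|_{x=0}$.
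The module $\cF(\cH)$ contains $\partial_x$ and $\cF(\cH')$.
Conversely, the $y$-component of an element of $\cF(\cH)$, restricted to $x=0$, lies in $\cF(\cH')$.
So
\begin{equation}\label{eq:Fb}
\cF_b(\cH)=\bbk\,\partial_x\oplus\cF_b(\cH'),
\end{equation}
and we conclude by applying the induction hypothesis to $\cH'$.
\end{proof}

\subsection{The product criterion}

\begin{theorem}\label{thm:criterion}
Let $\cH$ be a logarithmic F-bundle such that every component of $D$ is a pole.
A splitting $\cH=\bigoplus\cH_i$, spectral or not, is a product decomposition if and only if the natural map
\begin{equation}\label{eq:crit}
TB\longrightarrow\bigoplus_iTB/\cF(\cH_i)
\end{equation}
is surjective.
For $D=\emptyset$, this means that $e_i\,\mu(TB)\subset\mu(TB)$ for all $i$.
\end{theorem}

\begin{proof}
In a product, write a vector field as the sum $\xi=\sum\xi_i$ of its components along the factors.
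Then $\xi_j\in\cF(\cH_i)$ for $j\ne i$. So $\xi_i$ maps to $(0,\dots,\xi,\dots,0)$, and \eqref{eq:crit} is surjective.

Conversely, let $D^{(i)}$ be the union of the poles of $\cH_i$, so that $D=\bigcup D^{(i)}$.
Apply Lemma~\ref{lem:reduce} to $\cH_i$ over $(B,D^{(i)})$.
We get submersions $\pi_i\colon B\to B_i$ with $\cH_i\simeq\pi_i^*\cG_i$ and $D^{(i)}=\pi_i^{-1}(D_i)$.
The differential at $b$ of $(\pi_i)\colon B\to\prod B_i$ is the map $T_bB\to\bigoplus T_bB/\cF_b(\cH_i)$, which is \eqref{eq:crit} modulo $\fm$.
If it is surjective, then $B\simeq B_0\times\prod B_i$ for some germ $B_0$, which we absorb into one of the factors.

If $D=\emptyset$, then $TB/\cF(\cH_i)\simeq e_i\,\mu(TB)$, and \eqref{eq:crit} becomes $\mu\colon TB\to\bigoplus e_i\,\mu(TB)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Propositions~\ref{prop:formal} and~\ref{prop:NA}, and part (2) from Theorem~\ref{thm:criterion}.

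Suppose that $\cH$ is maximal.
A decomposition which extends to a splitting is stable under $\mu_b$.
Conversely, a stable decomposition is spectral by Lemma~\ref{lem:cyclic}, so it extends to a unique splitting.
By the same lemma $\mu(TB)=\cA$ is a ring containing the $e_i$, so the splitting is a product decomposition.

In any product decomposition, the isomorphism $w\mapsto\mu_b(w)h$ from $\bigoplus T_{b_i}B_i$ to $\bigoplus H_i$ is block diagonal.
So every factor $\cG_i$ is maximal, and consequently $\ker d\pi_i=\cF(\cH_i)$.
It follows that the functions on $B_i$ and the sections of $\cG_i$ are exactly the functions on $B$ and the sections of $\cH_i$ killed by $\cF(\cH_i)$.
This proves the uniqueness.
\end{proof}

The same proof applies over $\bbC$ when $K_b$ has a single eigenvalue, with Theorem~\ref{thm:complex}(1) in place of Proposition~\ref{prop:NA}.

\begin{remark}[Odd variables]
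For varieties with odd cohomology, the base is a supermanifold.
The proof of Theorem~\ref{thm:main} then needs the usual signs and three changes.
In Lemma~\ref{lem:hensel}, one works over the subring of series in the even coordinates, over which $\cO$ is finite.
In Lemma~\ref{lem:lift}, the brackets are supercommutators; idempotents of a supercommutative ring are even, so $a$ can be taken even.
In Lemma~\ref{lem:reduce}, one takes $X$ homogeneous. If $X$ and $x$ are odd, one replaces $X$ by $XxX=X-xX^2$, which lies in $\cF(\cH)$, sends $x$ to $1$ and has square zero; then \eqref{eq:Pi} reads $\Pi=1-xX$.
\end{remark}

\subsection{Unique factorization}

Here $D=\emptyset$.
Call an F-bundle \emph{trivial} if it is the zero bundle over a point, and \emph{indecomposable} if it is nontrivial and not a product of two nontrivial F-bundles.
The only indecomposable F-bundle of rank $0$ is the zero bundle over a line.

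\begin{theorem}\label{thm:UF}
Every F-bundle over a germ is a product of indecomposable F-bundles, which are unique up to order and isomorphism.
\end{theorem}

\begin{proof}
A factorization exists because the sum of the rank and of the dimension of the base is additive.
Consider two factorizations of $\cH$.
Denote their factors of positive rank by $\cG_i/B_i$ and $\cG_j'/B_j'$, with projections $\pi_i,\pi_j'$ and projectors $E_i,E_j'$.

A horizontal endomorphism of $\cH$ is determined by its restriction to $b$, since the equations in the $t$-directions determine its Taylor coefficients in $t$ recursively.
This restriction solves a linear differential equation over $\bbk(\!(u)\!)$.
So the horizontal endomorphisms form a finite-dimensional $\bbk$-algebra.
In such an algebra, any two complete systems of primitive orthogonal idempotents are conjugate up to order.
Refine $(E_i)$ and $(E_j')$ to such systems.
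After changing the second factorization by a horizontal automorphism of $\cH$, we may thus assume that the $E_i$ commute with the $E_j'$.

The horizontal idempotent $E_iE_j'$ of $\pi_i^*\cG_i$ is constant along the fibers of $\pi_i$, so it is the pullback of a horizontal idempotent $F$ of $\cG_i$.
By Theorem~\ref{thm:criterion}, $e_j'$ preserves $\mu(TB)$, hence also $e_i\,\mu(TB)$.
Restricting to a section $\sigma$ of $\pi_i$, we see that $F|_{u=0}$ preserves $\mu(TB_i)$.
By Theorem~\ref{thm:criterion} again, $F$ defines a product decomposition of $\cG_i$, so $F$ is $0$ or $1$.
Thus $E_iE_j'\in\{0,E_i\}$, and symmetrically $E_iE_j'\in\{0,E_j'\}$.
After reindexing, $E_i=E_i'$ for all $i$.

Since $\cG_i$ is indecomposable of positive rank, Lemma~\ref{lem:reduce} shows that $\cF_{b_i}(\cG_i)=0$, and likewise for $\cG_i'$.
By \eqref{eq:Fb},
\[ \ker d_b\pi_i=\cF_b(E_i\cH)=\ker d_b\pi_i'. \]
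Hence $\pi_i'\sigma\colon B_i\to B_i'$ is an isomorphism, and $\cG_i\simeq\sigma^*(E_i\cH)\simeq(\pi_i'\sigma)^*\cG_i'$.
The number of factors of rank $0$ is now determined by $\dim B$.
\end{proof}

\subsection{The optimal radius}

Let $\bbk$ be non-archimedean, with valuation ring $\bbk^\circ$ and residue characteristic $p\ge0$.
Recall that $\rho=|p|^{1/(p-1)}$ if $p>0$, and $\rho=1$ if $p=0$.

\begin{theorem}\label{thm:radius}
Let $\nabla$ be an F-bundle structure on the trivial bundle of rank $n$ over the open unit polydisk with coordinates $(t_1,\dots,t_n,u)$.
Assume that $u\nabla_{\partial_{t_j}}=u\partial_{t_j}+A_j$, where $A_j$ has entries in $\bbk^\circ\dbb{t,u}$.
Assume that for some $h\in(\bbk^\circ)^n$ the vectors $A_j(0)h$ form a basis of $(\bbk^\circ)^n$.
Let $(\bbk^\circ)^n=\bigoplus H_i^\circ$ be a decomposition stable under the $A_j(0)$.
\begin{enumerate}
\item The projectors $E_i$ have entries in $\bbk^\circ\dbb{t,u}$.
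\item The product decomposition identifies $\{|t|<\rho\}$ with a product of open polydisks of radius $\rho$, and it holds over $\{|t|<\rho\}\times\{|u|<1\}$.
\item For $p=0$ this is the whole polydisk. For $p>0$ the radius $\rho$ cannot be increased, even in rank $2$ with polynomial coefficients.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $R=\bbk^\circ\dbb{t}$ and $T^\circ=\bigoplus R\,\partial_{t_j}$.
The proof of Lemma~\ref{lem:cyclic} works over $R$ and over $\bbk^\circ$.
It shows that $\mu$ identifies $T^\circ$ with a commutative $R$-algebra $\cA^\circ$, and that the given projectors lie in $\cA^\circ/(t)$.
By $(t)$-adic completeness they lift to idempotents $e_i=\mu(\xi_i)$ with $\xi_i\in T^\circ$.
The operator $a=u\nabla_{\xi_i}$ preserves $R\dbb{u}^n$, so (1) follows from \eqref{eq:E}.

The module $\cH_i^\circ=E_iR\dbb{u}^n$ is free, as $R\dbb{u}$ is local.
The direct summand $\cF_i=\mu^{-1}((1-e_i)\cA^\circ)$ of $T^\circ$ consists of those $\xi\in T^\circ$ for which $\nabla_\xi$ preserves $\cH_i^\circ$.
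So it is closed under brackets, and Remark~\ref{rem:basis} gives a commuting basis $(X_k)$ with coefficients in $R$.
Let $\pi_i=\Pi y$ be the retraction given by Lemma~\ref{lem:descent} for $\cH_i$.
Its linear part is a surjection of free $\bbk^\circ$-modules with kernel $\cF_i|_{t=0}$.
Since $T^\circ\to\bigoplus T^\circ/\cF_i$ is an isomorphism, the linear part of $\pi=(\pi_i)$ is invertible over $\bbk^\circ$.

By Legendre's formula, $|\alpha!|\ge\rho^{|\alpha|-1}$ for $\alpha\ne0$.
So in \eqref{eq:Pi}, applied to $f\in R$ or $v\in\cH_i^\circ$, the coefficients of degree $d\ge1$ in $t$ have absolute value at most $\rho^{1-d}$.
On $\{|t|\le r,\ |u|<1\}$ with $r<\rho$, the terms of degree $d$ therefore have norm at most $r(r/\rho)^{d-1}$.
It follows that $\pi$ differs from its linear part by terms of norm less than $r$, so it is an automorphism of $\{|t|\le r\}$ by the contraction principle.
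Likewise, $\Pi$ changes a basis of $\cH_i^\circ$ by a matrix at distance at most $r<1$ from the identity, which is invertible.
This proves (2).

For (3), take
\[ \nabla=d+\diag\bigl(d(t_1/u)+dt_2,\ d(t_2/u)\bigr),\qquad h=(1,1). \]
Then $A_1=\diag(1,0)$ and $A_2=\diag(u,1)$, so the hypotheses hold.
Suppose that the product decomposition extends over $\{|t|<r\}$.
Since $\cF(\cH_1)$ is spanned by $\partial_{t_2}$, the disk $\{t_1=0,\ |t_2|<r\}$ lies in a fiber of $\pi_1$.
On this disk $\cH_1|_{u=0}$ then has a nonzero section killed by $\nabla_{\partial_{t_2}}=\partial_{t_2}+1$.
Such a section is a multiple of $\exp(-t_2)$, whose radius of convergence is $\rho$. So $r\le\rho$.
\end{proof}

\subsection{The logarithmic case}

Let $S$ be the germ with coordinates $q$, and $\tB$ the germ with coordinates $(q,\tau_1,\dots,\tau_s,t)$. Define
\[ \sigma\colon\tB\longrightarrow B,\qquad(q,\tau,t)\longmapsto(q_1\exp\tau_1,\dots,q_s\exp\tau_s,t). \]
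One recovers $\cH$ from $\sigma^*\cH$ by setting $\tau=0$.
In quantum cohomology, the $\tau_j$ are the degree $2$ variables made redundant by the divisor axiom.

\begin{theorem}\label{thm:log}
Let $\cH$ be a maximal logarithmic F-bundle over a formal or non-archimedean germ.
Every decomposition of $\cH_{b,0}$ stable under $\mu_b$ extends uniquely to a splitting $\cH=\bigoplus\cH_i$, and the following hold.
\begin{enumerate}
\item It is a product decomposition if and only if no component of $D$ is a pole of two summands.
\item There is always an isomorphism $(\pi_i)$ over $S$ from $\tB$ to a fiber product of germs $B_i$ smooth over $S$, such that $\sigma^*\cH_i\simeq\pi_i^*\cG_i$. Here $\cG_i$ is a logarithmic F-bundle over $B_i$, whose rank is the relative dimension of $B_i$ over $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
The splitting is given by Lemma~\ref{lem:cyclic} and Propositions~\ref{prop:formal} and~\ref{prop:NA}.

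(1) The condition is necessary, because in a product the divisors $\pi_i^{-1}(D_i)$ have no common component.
For the converse we use Theorem~\ref{thm:criterion}. Every component of $D$ is a pole of $\cH$, since $\mu_b(q_j\partial_{q_j})\ne0$.
Let $\xi$ be one of the fields $\partial_{q_j}$, $\partial_{t_l}$.
By assumption, $u\nabla_\xi$ preserves $\cH_i$ for all $i$ with at most one exception $i_0$.
For $i\ne i_0$ it induces an endomorphism of $\cH_i|_{u=0}$, which we extend by zero to $\cH|_{u=0}$.
By flatness this endomorphism commutes with $\mu(\Tlog)$, so by Lemma~\ref{lem:cyclic} it equals $\mu(\xi_i)$ for some $\xi_i\in\Tlog$.
Under \eqref{eq:crit}, $\xi_i$ maps to the element with $\xi$ in position $i$ and $0$ elsewhere.
The same holds in position $i_0$ for $\xi-\sum_{i\ne i_0}\xi_i$.
So \eqref{eq:crit} is surjective.

(2) Let $T_{\tB/S}$ be spanned by the $\partial_{\tau_j}$ and $\partial_{t_l}$.
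The differential of $\sigma$ identifies it with $\sigma^*\Tlog$, so $\mu\colon T_{\tB/S}\to\sigma^*\cA$ is an isomorphism.
The direct summand
\[ \cF_i=\mu^{-1}\bigl((1-e_i)\sigma^*\cA\bigr)=T_{\tB/S}\cap\cF(\sigma^*\cH_i) \]
is closed under brackets, and its corank is the rank of $\cH_i$.
By Remark~\ref{rem:basis} and Lemma~\ref{lem:descent}, $\sigma^*\cH_i$ is pulled back along a submersion $\pi_i\colon\tB\to B_i$ with $\ker d\pi_i=\cF_i$.
It is a map over $S$, because $\cF_i$ kills the $q_j$.
The relative differential of $(\pi_i)$ is the isomorphism $T_{\tB/S}\to\bigoplus T_{\tB/S}/\cF_i$, so $(\pi_i)$ is an isomorphism onto the fiber product.
\end{proof}

The condition in (1) does fail in geometry.
At the limiting point of a projective bundle over a variety $X$ of positive dimension, each summand is a copy of $H^*(X)$ on which $\mu_b(q\partial_q)$ acts by an ample class \cite[\S5]{HYZZ}.
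So $\{q=0\}$ is a pole of every summand.

\section{Application: splitting of the quantum connection}\label{sec:seidel}

In this section, we apply Lemma~\ref{lem:lift} over an arbitrary coefficient ring.

\subsection{Quantum cohomology over divided power series}

Let $M$ be a closed monotone symplectic manifold, and $L=H^*(M;\bbZ)/\mathrm{torsion}$.
We use the following facts from \cite[Chapters 7 and 11]{MS}.
The genus zero Gromov-Witten invariants $\langle x_1,\dots,x_k\rangle_\beta$, $k\ge3$, are graded symmetric multilinear forms on $L$ with values in $\bbZ$.
They vanish unless $\sum\deg x_i=\dim M+2c_1(\beta)+2(k-3)$, and finitely many $\beta$ contribute for each value of $c_1(\beta)$.
They satisfy the divisor axiom $\langle c_1,x_1,\dots,x_k\rangle_\beta=c_1(\beta)\langle x_1,\dots,x_k\rangle_\beta$.
The big quantum product which they define over $\bbQ$ is associative, with unit $1$.

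The Poincar\'e pairing on $L$ is unimodular. So for $k\ge2$ there are maps $m_k\colon L^{\otimes k}\to L[q]$ with
\[ (m_k(x_1,\dots,x_k),y)=\sum_\beta q^{c_1(\beta)}\langle x_1,\dots,x_k,y\rangle_\beta. \]
Let $R$ be a commutative ring, $\Lambda=R[q^{\pm1}]$ and $H=L\otimes\Lambda$.
The small quantum product on $H$ is $x\ast y=m_2(x,y)$.

Choose a homogeneous basis $T_0,\dots,T_N$ of $L^{\mathrm{even}}$.
Let $C_R=\prod_{\alpha\in\bbN^{N+1}}\Lambda\,t^{[\alpha]}$ be the ring of divided power series, in which $t^{[\alpha]}t^{[\alpha']}=\binom{\alpha+\alpha'}{\alpha}t^{[\alpha+\alpha']}$.
It carries the derivation $q\partial_q$, and derivations $\partial_j$ which lower $\alpha_j$ by one.
Define a $C_R$-bilinear product on $L\otimes C_R$ by
\[ x\star y=\sum_\alpha t^{[\alpha]}\,m_{|\alpha|+2}(x,y,T^\alpha)\qquad(x,y\in L), \]
where $T^\alpha$ stands for $\alpha_j$ insertions of $T_j$ for each $j$.
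Under the embedding $C_\bbZ\subset\bbQ[q^{\pm1}]\dbb{t}$ given by $t^{[\alpha]}=t^\alpha/\alpha!$, this is the big quantum product.
So it is associative and unital over $C_\bbZ$, and hence over $C_R$.

On $V=(L\otimes C_R)\dbb{u}$, consider the operators
\[ \nabla_j=u\partial_j+T_j\star,\qquad\nabla_q=uq\partial_q+c_1\star. \]
The symmetry of the $m_k$ gives $\partial_i(T_j\star)=\partial_j(T_i\star)$, and the divisor axiom gives $q\partial_q(T_j\star)=\partial_j(c_1\star)$.
Together with associativity, these identities show that the operators commute with each other.
Put $\deg q=\deg u=2$ and $\deg t^{[\alpha]}=\sum\alpha_j(2-\deg T_j)$.
Then $\star$ has degree $0$, and $\nabla_j$ has degree $\deg T_j$.

\subsection{The splitting}

\begin{theorem}\label{thm:seidel}
Let $\varepsilon_1,\dots,\varepsilon_r\in H$ be orthogonal idempotents of degree $0$ for the small quantum product, with sum $1$.
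Then there are canonical orthogonal $\Lambda\dbb{u}$-linear projectors $P_1,\dots,P_r$ on $H\dbb{u}$, of degree $0$ and with sum $1$, such that
\[ P_i|_{u=0}=\varepsilon_i\ast,\qquad[P_i,\ uq\partial_q+c_1\ast]=0. \]
The projector $P_i$ depends only on $\varepsilon_i$.
Its formation commutes with ring homomorphisms $R\to R'$ and with symplectomorphisms.
\end{theorem}

\begin{proof}
The commutative ring $(L^{\mathrm{even}}\otimes C_R,\star)$ is complete for the multiplicative filtration by the ideals $\{|\alpha|\ge k\}$, and its quotient by the first ideal is $(H^{\mathrm{even}},\ast)$.
So the $\varepsilon_i$ lift uniquely to idempotents
\[ \tilde\varepsilon_i=\sum_jf_{ij}T_j,\qquad f_{ij}\in C_R, \]
which are orthogonal with sum $1$.
They are given by \eqref{eq:E} with $a=\varepsilon_i$ in this ring, so they have degree $0$.

Let $\Sigma$ consist of $C_R\dbb{u}$, $\nabla_q$ and the $\nabla_j$, acting on $V$.
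These operators commute with $u$. Their other commutators vanish, except for $[\nabla_j,f]=u\,\partial_jf$ and $[\nabla_q,f]=uq\,\partial_qf$.
So Lemma~\ref{lem:lift} applies to the operators
\[ a_i=\sum_jf_{ij}\nabla_j, \]
which have degree $0$ and induce $\tilde\varepsilon_i\star$ modulo $u$.
We obtain orthogonal projectors $E_i$ with sum $1$ which commute with $\Sigma$. They have degree $0$ by \eqref{eq:E}.
Being $C_R\dbb{u}$-linear, they are matrices over $C_R\dbb{u}$, and they satisfy
\[ uq\,\partial_qE_i+[c_1\star,E_i]=0. \]
Let $P_i$ be the image of $E_i$ under the homomorphism $C_R\to\Lambda$ which kills $t^{[\alpha]}$ for $\alpha\ne0$.
This homomorphism commutes with $q\partial_q$ and takes $\star$ to $\ast$, so the $P_i$ have the stated properties.

By Lemma~\ref{lem:lift}, $E_i$ is the only idempotent matrix over $C_R\dbb{u}$ which commutes with $\nabla_q$ and the $\nabla_j$ and reduces to $\tilde\varepsilon_i\star$.
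This characterization involves only $\varepsilon_i$, and it is preserved by a change of $R$.
A change of the basis $(T_j)$, or a symplectomorphism, induces an integral linear change of the variables $t$, which respects $C_R$, the product $\star$ and the span of the $\nabla_j$.
So it preserves the characterization as well, and the $P_i$ are canonical.
\end{proof}

If the order of the torsion subgroup of $H^*(M;\bbZ)$ is invertible in $R$, then $L\otimes R=H^*(M;R)$.
The images of the $P_i$ are then the summands asked for in \cite[Conjecture 1.1]{Seidel}.

\end{document}
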